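\documentclass[leqno]{article}

\usepackage{amsmath, amsthm, amssymb, enumitem}
\usepackage{hyperref}
\setenumerate{label={\rm(\arabic*)}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{examples}[equation]{Examples}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\kbar}{\overline{k}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
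\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Trace}{Trace}

\begin{document}
\title{Isospectral incommensurable lattices in simple groups over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Applying the Chevalley anti-involution at finitely many places transfers test functions between inner forms of an adjoint group over a number field. We prove that this transfer preserves the trace of the regular representation if the group is compact at one real place. Consequently every isotropic adjoint group of type $A_n$, $D_{2n+1}$ ($n\geq 2$) or $E_6$ over a local field of characteristic zero contains arbitrarily large families of representation equivalent, pairwise incommensurable lattices. For $p$-adic $\PGL_d$ this solves a problem of Lubotzky, Samuels and Vishne.
\end{abstract}

\section{Introduction}

Let $F$ be a local field of characteristic zero, and let $G$ be the group of $F$-points of an isotropic, absolutely simple, adjoint $F$-group. Two cocompact lattices $\Gamma,\Gamma'\subset G$ are \emph{representation equivalent} if
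\begin{equation}\label{equivalence_equation}
L^2(\Gamma\backslash G)\cong L^2(\Gamma'\backslash G)
\end{equation}
as unitary representations of $G$. The corresponding quotients of the Bruhat--Tits building, or of the symmetric space, are then isospectral. We call $\Gamma$ and $\Gamma'$ \emph{commensurable} if some automorphism of $G$ carries a finite-index subgroup of $\Gamma$ onto a finite-index subgroup of $\Gamma'$. The isospectral pairs of Vign\'eras \cite{Vigneras} and Sunada \cite{Sunada} are commensurable, and Reid \cite{Reid} proved that isospectral arithmetic quotients of $\PGL_2(\R)$ or $\PGL_2(\C)$ always are. This paper determines the groups of higher rank in which \eqref{equivalence_equation} forces commensurability.

Lubotzky, Samuels and Vishne \cite{LSV} constructed incommensurable isospectral lattices in $\PGL_d(\R)$ and $\PGL_d(\C)$ for $d\geq 3$, and also in $\PGL_d$ over local fields of positive characteristic. They used the Jacquet--Langlands correspondence for division algebras. When $F$ is $p$-adic, $\PGL_d(F)$ has no lattices of this inner type, and they left the following problem open: are there torsion-free cocompact arithmetic lattices in $\PGL_d(F)$ whose quotient complexes are isospectral and not commensurable?

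For general $G$, Prasad and Rapinchuk \cite{PR_weak} isolated the types
\begin{equation}\label{types_equation}
A_n\ (n\geq 2),\qquad D_{2n+1}\ (n\geq 2),\qquad E_6,
\end{equation}
which are those whose Weyl group does not contain $-1$. In all other types, their work and that of Garibaldi \cite{Garibaldi} and of Bhagwat, Pisolkar and Rajan \cite{BPR} shows that representation equivalent arithmetic lattices are commensurable. In the types \eqref{types_equation}, Prasad and Rapinchuk constructed incommensurable locally symmetric spaces whose closed geodesics have the same lengths up to rational factors \cite[\S 9]{PR_weak}, and they asked for isospectral examples \cite[\S 10]{PR_survey}.

We solve both problems. In Theorem \ref{main_theorem} we show that \emph{every $G$ of one of the types \eqref{types_equation}, over every $F$, contains arbitrarily large finite families of torsion-free cocompact arithmetic lattices that are representation equivalent and pairwise incommensurable.} The consequences for buildings and symmetric spaces are Corollaries \ref{building_corollary} and \ref{symmetric_corollary}. In rank at least two, then, such families exist exactly in the types \eqref{types_equation}. For $p$-adic groups of types $D_{2n+1}$ and $E_6$ we show further that any two weakly commensurable lattices, in the sense of \cite{PR_weak}, are commensurable with a representation equivalent pair (Corollary \ref{converse_corollary}).

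These results come from an identity of traces. Let $H$ be an adjoint group over a number field $k$, compact at some real place, and let $S$ be a finite set of places. Changing the signs of the local invariants of $H$ at the places in $S$ gives an inner form $H'$. It is isomorphic to $H$ over every completion of $k$, but in general not over $k$. There is a bijection $\phi:H(\A)\to H'(\A)$ that preserves products outside $S$ and reverses them at $S$. We prove in Theorem \ref{trace_theorem} that
\[
\Trace\big(f\,\big|\, L^2(H(k)\backslash H(\A))\big)=\Trace\big(f\circ\phi^{-1}\,\big|\, L^2(H'(k)\backslash H'(\A))\big).
\]
On the spectral side, $\phi$ replaces the local components at $S$ by their contragredients, so the identity says that this operation preserves automorphic multiplicities (Corollary \ref{multiplicity_corollary}). It takes the place of the Jacquet--Langlands correspondence in \cite{LSV}.

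The proof is a computation on the geometric side. By work of Langlands and Kottwitz, an adelic conjugacy class within a given stable class is rational precisely when a certain sum of local invariants vanishes. We show that $\phi$ changes the signs of the terms indexed by $S$. Compactness at a real place forces the sum to lie in a group of exponent two, so the signs have no effect. No endoscopic transfer is needed.

\section{Inner forms and the Chevalley involution}\label{forms_section}

Let $k$ be a number field, with ring of adeles $\A$. For each place $w$ we fix an embedding $\kbar\to\kbar_w$ of algebraic closures. Let $H^*$ be a quasi-split semisimple $k$-group of adjoint type. Our basic reference for algebraic groups over number fields is \cite{Platonov-Rapinchuk}.

A cocycle $z\in Z^1(k,H^*)$ determines an inner form $H_z$, namely the group $H^*(\kbar)$ with $\sigma\in\Gal(\kbar/k)$ acting by $\Ad(z_\sigma)\circ\sigma$. Given two cocycles $x,z$ and an element $g\in H^*(\kbar)$, the map $\Ad(g):H_x\to H_z$ is defined over $k$ if and only if
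\begin{equation}\label{cocycle_equation}
x_\sigma=g^{-1}z_\sigma\,\sigma(g)\quad\text{for all }\sigma.
\end{equation}
The same conventions apply over $k_w$. We write $[z]$ for the class of $z$ in $H^1(k,H^*)$, and $[z]_w$ for its class in $H^1(k_w,H^*)$.

Let $I$ be a connected reductive $k$-group with a maximal $k$-torus $T$. The quotient $\pi_1(I)$ of $X_*(T)$ by the coroot lattice is a Galois module. It does not depend on $T$, and it is the same for all inner forms of $I$. Let $A(I)$ and $A_w(I)$ be the torsion subgroups of its coinvariants under $\Gal(\kbar/k)$ and $\Gal(\kbar_w/k_w)$, respectively. Let $\ker^1(k,I)\subset H^1(k,I)$ be the set of classes that are trivial at every place, and let $\tau(I)$ be the Tamagawa number. We need the following known results.

\begin{theorem}\label{cohomology_theorem}
Let $I$ be a connected reductive $k$-group.
\begin{enumerate}
\item For each $w$ there is a map of pointed sets $H^1(k_w,I)\to A_w(I)$, equivariant for automorphisms of $I$, and bijective if $w$ is finite. We let $\alpha_w$ denote its composite with $A_w(I)\to A(I)$.
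\item A family of classes $x_w\in H^1(k_w,I)$ comes from $H^1(k,I)$ if and only if almost all $x_w$ are trivial and $\sum_w\alpha_w(x_w)=0$.
\item $\tau(I)\cdot|\ker^1(k,I)|=|A(I)|$.
\item If $I$ is adjoint, then $H^1(k,I)\to\prod_w H^1(k_w,I)$ is injective.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (1) and (2) are due to Kottwitz \cite[Theorem 1.2, Proposition 2.6]{Kottwitz_elliptic}; see \cite{Borovoi} for the formulation in terms of $\pi_1$. Part (3) is Sansuc's formula \cite[\S 10]{Sansuc}, together with the theorem that simply connected groups have Tamagawa number one \cite{Kottwitz_Tamagawa}, \cite{Chernousov}. Part (4) is \cite[Theorem 6.22]{Platonov-Rapinchuk}.
\end{proof}

Real places will enter through a standard observation.

\begin{lemma}\label{two_lemma}
If $I$ has a maximal $k$-torus $T$ that is anisotropic at some real place, then $2A(I)=0$.
\end{lemma}

\begin{proof}
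Complex conjugation at that place acts by $-1$ on $X_*(T)$, and hence on $\pi_1(I)$.
\end{proof}

We next choose a Chevalley involution that inverts a representative of every stable class of maximal tori. The involution is D.~Prasad's duality involution \cite{DPrasad}. Its relation to Kostant's section goes back to Kostant and Rallis \cite{Kostant-Rallis}, and the use of that section to find rational representatives follows Kottwitz \cite{Kottwitz_Lie}.

\begin{proposition}\label{theta_proposition}
There is a $k$-automorphism $\theta$ of $H^*$, with $\theta^2=1$, having the following properties.
\begin{enumerate}
\item $\theta$ induces the opposition involution of the Dynkin diagram, and it acts by $-1$ on $\pi_1(H^*)$.
\item Let $z\in Z^1(k,H^*)$, and let $T$ be a maximal $k$-torus of $H_z$. There are a maximal $k$-torus $T_0\subset H^*$ and an element $g\in H^*(\kbar)$ such that
\[
T=gT_0g^{-1},\qquad g^{-1}z_\sigma\sigma(g)\in T_0(\kbar)\ \text{ for all }\sigma,\qquad \theta(t)=t^{-1}\ \text{ for all }t\in T_0.
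\]
In particular, $\Ad(g):T_0\to T$ is defined over $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a Galois-stable pinning of $H^*$, with maximal torus $T^*$, and let $w_\circ$ be the longest element of the Weyl group. The involution $-w_\circ$ commutes with every automorphism of the based root datum, so the corresponding pinned automorphism $\theta_0$ is defined over $k$. Since $H^*$ is adjoint, the half-sum $\rho^\vee$ of the positive coroots is a cocharacter of $T^*$. It is defined over $k$ and fixed by $\theta_0$. The automorphism
\[
\theta=\Ad(\rho^\vee(-1))\circ\theta_0
\]
therefore satisfies $\theta^2=1$ and (1).

Let $\h=\Lie H^*$, and let $(e,2\rho^\vee,e^-)$ be the principal $\mathfrak{sl}_2$-triple attached to the pinning. It is defined over $k$ and fixed by $\theta_0$, so $d\theta$ negates both $e$ and $e^-$. The linear map $\iota=-d\theta$ thus preserves the affine space
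\[
\mathcal S=e+\{X\in\h\ |\ [X,e^-]=0\}.
\]
On $\Lie T^*$ we have $\iota=w_\circ$. By Chevalley's restriction theorem, $P\circ\iota=P$ for every invariant polynomial $P$ on $\h$. Kostant has shown that the invariant polynomials define an isomorphism from $\mathcal S$ onto the adjoint quotient $\h/\!/H^*$ \cite{Kostant}. Hence $\iota$ is the identity on $\mathcal S$.

Now take $z$ and $T$ as in (2), and choose a regular $k$-rational element $X\in\Lie T$. Its image in $\h/\!/H^*$ is $k$-rational, because inner automorphisms act trivially on that quotient. So $X=\Ad(g)X_0$ for some $X_0\in\mathcal S(k)$ and $g\in H^*(\kbar)$. The centraliser $T_0$ of $X_0$ is a maximal $k$-torus, and $T=gT_0g^{-1}$. The equation $\Ad(z_\sigma)\sigma(X)=X$ says that $g^{-1}z_\sigma\sigma(g)$ centralises $X_0$, so this element lies in $T_0(\kbar)$.

Since $d\theta(X_0)=-X_0$, the torus $T_0$ is stable under $\theta$. By (1), the restriction of $\iota$ to $\Lie T_0$ is an element of the Weyl group of $T_0$. It fixes the regular element $X_0$, so it is trivial. Thus $\theta$ inverts $T_0$.
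\end{proof}

\begin{definition}\label{twist_definition}
Let $S$ be a finite set of places. Put $\theta_w=\theta$ for $w\in S$, and $\theta_w=\mathrm{id}$ for $w\notin S$. A cocycle $z'\in Z^1(k,H^*)$ is an \emph{$S$-twist} of $z$ if $[z']_w=[\theta_w(z)]_w$ for every $w$.
\end{definition}

Given an $S$-twist, choose for each $w$ an element $a_w\in H^*(\kbar_w)$ such that
\[
z'_\sigma=a_w\,\theta_w(z_\sigma)\,\sigma(a_w)^{-1}\quad\text{for all }\sigma\in\Gal(\kbar_w/k_w).
\]
Then $\psi_w=\Ad(a_w)\circ\theta_w$ is an isomorphism $H_z\to H_{z'}$ over $k_w$. At almost all places the two cocycles are unramified and integral, and Lang's theorem allows us to take $a_w$ integral. With such a choice, the $\psi_w$ assemble into an isomorphism $\psi:H_z(\A)\to H_{z'}(\A)$. We define a homeomorphism $\phi=\prod_w\phi_w$ between the same groups by
\begin{equation}\label{phi_equation}
\phi_w(h)=\begin{cases}\psi_w(h)^{-1}&\text{if }w\in S,\\ \psi_w(h)&\text{if }w\notin S.\end{cases}
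\end{equation}

\begin{examples}\phantomsection\label{twist_examples}
\begin{enumerate}
\item Existence: Suppose that $H_z$ is compact at a real place. Lemma \ref{two_lemma} gives $2A(H^*)=0$, so $\theta$ acts trivially on $A(H^*)$. By Theorem \ref{cohomology_theorem}(1) and (2), $z$ has an $S$-twist for every $S$.

\item Inner involutions: If the Weyl group contains $-1$, then $\theta=\Ad(\rho^\vee(-1))$. In this case $z$ is an $S$-twist of itself for every $S$, and we may take $\psi=\mathrm{id}$.

\item The types \eqref{types_equation}: Here the opposition involution is the only nontrivial symmetry of the Dynkin diagram. Every automorphism of $H^*$ over an algebraic closure is therefore of the form $\Ad(a)$ or $\Ad(a)\circ\theta$. It follows from \eqref{cocycle_equation} that $H_z\cong H_{z'}$ over $k$ if and only if $[z']$ equals $[z]$ or $[\theta(z)]$, and likewise over each $k_w$.

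The quasi-split forms of each of these types are classified by quadratic \'etale algebras, and such an algebra over $k$ is determined by its completions. So two adjoint $k$-groups of one of these types are isomorphic over every $k_w$ if and only if they can be written as $H_z$ and $H_{z'}$, with $z'$ an $S$-twist of $z$ for some $S$.
\end{enumerate}
\end{examples}

\section{Comparing traces on inner forms}\label{trace_section}

Throughout this section $z'$ is an $S$-twist of $z$, and we write $H=H_z$ and $H'=H_{z'}$. We assume that $H$, and therefore also $H'$, is compact at some real place. Both groups are then anisotropic over $k$, so their rational elements are semisimple and their adelic quotients are compact.

Fix a nonzero invariant differential form $\omega$ of top degree on $H^*$, defined over $k$. It is also $k$-rational on $H$ and $H'$, and we use the Haar measures $|\omega|_w$ and $\prod_w|\omega|_w$ on both groups. Let $R$ and $R'$ be the regular representations on $L^2(H(k)\backslash H(\A))$ and $L^2(H'(k)\backslash H'(\A))$. By a \emph{test function} we mean a product $f=\prod_w f_w$, where $f_w\in C_c^\infty(H(k_w))$ and almost every $f_w$ is the characteristic function of the integral points. We put $f'_w=f_w\circ\phi_w^{-1}$ and $f'=\prod_w f'_w$.

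\begin{theorem}\label{trace_theorem}
For every test function $f$ one has $\Trace R(f)=\Trace R'(f')$.
\end{theorem}

We begin by grouping the terms of the trace formula into stable classes. This method is due to Langlands \cite{Langlands} and Kottwitz \cite[\S 9]{Kottwitz_elliptic}; Labesse \cite{Labesse} treats disconnected centralisers. We give the argument in full, since we need a formula that refers both $H$ and $H'$ to the same base points in $H^*$.

\subsection*{Stable conjugacy}

For a semisimple element $\gamma$ of $H^*$ or of one of its inner forms, let $Z_\gamma$ be the centraliser and $I_\gamma$ its identity component. For semisimple $\delta\in H^*(k)$, put
\[
Y(\delta,z)=\{g\in H^*(\kbar)\ |\ g^{-1}z_\sigma\sigma(g)\in I_\delta(\kbar)\text{ for all }\sigma\}.
\]
If $g\in Y(\delta,z)$, then $\gamma=g\delta g^{-1}$ lies in $H_z(k)$, and we say that $\gamma$ is \emph{stably conjugate} to $\delta$. Taking $z=1$ gives the usual equivalence relation on the semisimple elements of $H^*(k)$. The elements $\delta$ to which a given $\gamma$ is stably conjugate form a single equivalence class, if there are any.

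\begin{lemma}\label{representative_lemma}
Every element of $H(k)$ or of $H'(k)$ is stably conjugate to some $\delta\in H^*(k)$ such that $\theta(\delta)=\delta^{-1}$ and such that $\theta$ acts trivially on $A(I_\delta)$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the given element, and let $T$ be a maximal $k$-torus of $I_\gamma$. Then $T$ contains $\gamma$, and is a maximal torus of the ambient group. Take $T_0$ and $g$ as in Proposition \ref{theta_proposition}(2), and put $\delta=g^{-1}\gamma g\in T_0(k)$. Since $T_0\subset I_\delta$, the element $\gamma$ is stably conjugate to $\delta$.

The involution $\theta$ inverts $T_0$. It therefore inverts $\delta$, preserves $I_\delta$, and acts by $-1$ on $\pi_1(I_\delta)$. The torus $T_0\cong T$ is anisotropic at a real place, so $-1$ is the identity on $A(I_\delta)$ by Lemma \ref{two_lemma}.
\end{proof}

Let $D(\delta,z)$ be the fibre of $H^1(k,I_\delta)\to H^1(k,H^*)$ over $[z]$. Sending $g$ to the cocycle \eqref{cocycle_equation} gives a bijection
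\[
H(k)\backslash Y(\delta,z)/I_\delta(\kbar)\xrightarrow{\ \cong\ }D(\delta,z).
\]
Each $x\in D(\delta,z)$ thus determines an element $\gamma_x=g\delta g^{-1}\in H(k)$ up to $H(k)$-conjugacy, and $\Ad(g)$ identifies the twist of $I_\delta$ by $x$ with $I_{\gamma_x}$. Let $n_\delta$ be the number of $k$-points of the finite group $Z_\delta/I_\delta$.

\begin{lemma}\label{counting_lemma}
If $\gamma\in H(k)$ is stably conjugate to $\delta$, then the number of $x\in D(\delta,z)$ with $\gamma_x$ conjugate to $\gamma$ is $n_\delta/[Z_\gamma(k):I_\gamma(k)]$.
\end{lemma}

\begin{proof}
Write $\gamma=g\delta g^{-1}$ with $g\in Y(\delta,z)$. For $c\in Z_\delta(\kbar)$, the product $gc$ lies in $Y(\delta,z)$ if and only if the image of $c$ in $Z_\delta/I_\delta$ is $k$-rational. So exactly $n_\delta$ points of $Y(\delta,z)/I_\delta(\kbar)$ conjugate $\delta$ to $\gamma$. We are counting the orbits of $Z_\gamma(k)$ on these points, and the stabiliser of each point is $I_\gamma(k)$.
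\end{proof}

\subsection*{Orbital integrals}

Fix a nonzero invariant $k$-rational form $\omega_\delta$ of top degree on $I_\delta$. The Tamagawa measure on $I_\delta(\A)$ can be written as $\prod_w\lambda_w|\omega_\delta|_w$. The constants $\lambda_w>0$ depend only on $k$, on $\dim I_\delta$, and on the Galois module of characters of $I_\delta$. The same formula therefore gives the Tamagawa measure on every inner form of $I_\delta$.

Let $D_w(\delta,z)$ be the fibre of $H^1(k_w,I_\delta)\to H^1(k_w,H^*)$ over $[z]_w$. Given $x\in D_w(\delta,z)$, choose $g\in H^*(\kbar_w)$ such that \eqref{cocycle_equation} is a cocycle in $I_\delta$ representing $x$, and put $\gamma=g\delta g^{-1}\in H(k_w)$. The map $\Ad(g)$ carries $\omega_\delta$ to a $k_w$-rational form on $I_\gamma$, so $\lambda_w|\omega_\delta|_w$ defines a Haar measure on $I_\gamma(k_w)$. We set
\[
O_w(x,f_w)=\int_{I_\gamma(k_w)\backslash H(k_w)}f_w(h^{-1}\gamma h)\,dh.
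\]
The element $g$ is unique up to $H(k_w)$ on the left and $I_\delta(\kbar_w)$ on the right, so the integral does not depend on its choice. The integrals $O'_w$ on $H'$ are defined in the same way.

\begin{lemma}\label{matching_lemma}
Suppose that $\theta(\delta)=\delta^{-1}$. For every place $w$, the map $x\mapsto\theta_w(x)$ is a bijection $D_w(\delta,z)\to D_w(\delta,z')$, and
\[
O'_w(\theta_w(x),f'_w)=O_w(x,f_w).
\]
\end{lemma}

\begin{proof}
The automorphism $\theta_w$ preserves $I_\delta$, so the first assertion follows from Definition \ref{twist_definition}. Let $g$ and $\gamma$ be attached to $x$ as above, and put $g'=a_w\theta_w(g)$. Then
\[
g'^{-1}z'_\sigma\,\sigma(g')=\theta_w\big(g^{-1}z_\sigma\,\sigma(g)\big),
\]
so $g'$ and $\gamma'=g'\delta g'^{-1}$ are attached to $\theta_w(x)$. We also have
\begin{equation}\label{intertwining_equation}
\psi_w\circ\Ad(g)=\Ad(g')\circ\theta_w.
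\end{equation}
Evaluating at $\delta$ shows that $\psi_w(\gamma)$ equals $\gamma'^{-1}$ if $w\in S$, and $\gamma'$ if $w\notin S$. In both cases $\psi_w(I_\gamma)=I_{\gamma'}$, and \eqref{phi_equation} gives
\[
\phi_w(h^{-1}\gamma h)=\psi_w(h)^{-1}\,\gamma'\,\psi_w(h)\quad\text{for all }h\in H(k_w).
\]
Since $\theta^2=1$, the automorphism $\theta$ multiplies each of $\omega$ and $\omega_\delta$ by a sign. By \eqref{intertwining_equation}, $\psi_w$ therefore preserves the measures on the groups and on the centralisers. The substitution $h'=\psi_w(h)$ now identifies the two integrals.
\end{proof}

\subsection*{The trace formula}

Let $E(\delta,z)$ be the set of families $(x_w)\in\prod_w D_w(\delta,z)$ such that almost all $x_w$ are trivial and
\begin{equation}\label{obstruction_equation}
\sum_w\alpha_w(x_w)=0\quad\text{in }A(I_\delta).
\end{equation}

\begin{proposition}\label{expansion_proposition}
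Let $\Delta$ be any set of representatives for the semisimple stable classes in $H^*(k)$. For every test function $f$,
\[
\Trace R(f)=\sum_{\delta\in\Delta}\frac{|A(I_\delta)|}{n_\delta}\sum_{(x_w)\in E(\delta,z)}\ \prod_w O_w(x_w,f_w).
\]
Only finitely many terms are nonzero, and $E(\delta,z)$ is empty unless some element of $H(k)$ is stably conjugate to $\delta$.
\end{proposition}

\begin{proof}
Selberg's trace formula for the compact quotient $H(k)\backslash H(\A)$ reads
\[
\Trace R(f)=\sum_\gamma\frac{\tau(I_\gamma)}{[Z_\gamma(k):I_\gamma(k)]}\int_{I_\gamma(\A)\backslash H(\A)}f(h^{-1}\gamma h)\,dh.
\]
Here $\gamma$ runs over the conjugacy classes of $H(k)$, and finitely many of them contribute. Each adelic integral is the product of the corresponding local integrals. By Lemma \ref{representative_lemma}, each $\gamma$ is stably conjugate to exactly one $\delta\in\Delta$. Lemma \ref{counting_lemma} then gives
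\[
\Trace R(f)=\sum_{\delta\in\Delta}\frac{1}{n_\delta}\sum_{x\in D(\delta,z)}\tau(I_{\gamma_x})\prod_w O_w(x_w,f_w),
\]
where $x_w$ is the localisation of $x$.

By Theorem \ref{cohomology_theorem}(2), localisation maps $D(\delta,z)$ into $E(\delta,z)$, and every family in $E(\delta,z)$ comes from some $x\in H^1(k,I_\delta)$. The image of such an $x$ in $H^1(k,H^*)$ agrees with $[z]$ at every place, so it equals $[z]$ by Theorem \ref{cohomology_theorem}(4). Thus $D(\delta,z)$ is the full preimage of $E(\delta,z)$, and maps onto it. Twisting by $x$ identifies the fibre through $x$ with $\ker^1(k,I_{\gamma_x})$. By Theorem \ref{cohomology_theorem}(3), the numbers $\tau(I_{\gamma_x})$ in each fibre add up to $|A(I_\delta)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace_theorem}]
Choose $\Delta$ so that each class which comes from $H(k)$ or $H'(k)$ is represented by an element $\delta$ as in Lemma \ref{representative_lemma}. Apply Proposition \ref{expansion_proposition} to both groups. The remaining classes contribute to neither trace.

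For $\delta$ as in Lemma \ref{representative_lemma}, and any $x_w\in H^1(k_w,I_\delta)$, Theorem \ref{cohomology_theorem}(1) gives
\[
\alpha_w(\theta_w(x_w))=\theta_w(\alpha_w(x_w))=\alpha_w(x_w).
\]
So the map $(x_w)\mapsto(\theta_w(x_w))$ preserves the sum in \eqref{obstruction_equation}. By Lemma \ref{matching_lemma} it is a bijection $E(\delta,z)\to E(\delta,z')$ that preserves every local orbital integral. The two expansions therefore agree term by term.
\end{proof}

\subsection*{Multiplicities}

We shall use the following form of the linear independence of characters \cite[Lemma 16.1.1]{JL}. Suppose that a dense $*$-subalgebra of the $L^1$-algebra of a unimodular group acts by trace-class operators in two unitary representations, with the same traces. Then the two representations are equivalent.

For an irreducible unitary representation $\pi=\bigotimes_w\pi_w$ of $H(\A)$, let
\[
\pi'=\Big(\bigotimes_{w\in S}\pi_w^\vee\otimes\bigotimes_{w\notin S}\pi_w\Big)\circ\psi^{-1},
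\]
where $\pi_w^\vee$ is the contragredient. This is an irreducible unitary representation of $H'(\A)$.

\begin{corollary}\label{multiplicity_corollary}
The multiplicity of $\pi$ in $R$ equals the multiplicity of $\pi'$ in $R'$.
\end{corollary}

\begin{proof}
For a test function $f$, the operator $\pi'(f')$ is obtained from $\pi(f)$ by transposing the tensor factors indexed by $S$. The two operators have the same trace and the same trace norm. Let $R''$ be the sum of the representations $\pi$, each taken with the multiplicity of $\pi'$ in $R'$. Then $R''(f)$ is of trace class, with trace $\Trace R'(f')=\Trace R(f)$. The test functions span a dense $*$-subalgebra of $L^1(H(\A))$, so $R''\cong R$.
\end{proof}

\begin{remark}
In the situation of Examples \ref{twist_examples}(2), the corollary says that multiplicities in $R$ are unchanged when a single local component is replaced by its contragredient. For the relation between contragredients and the Chevalley involution in the local Langlands correspondence, see \cite{Adams-Vogan}, \cite{Kaletha} and \cite{DPrasad}.
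\end{remark}

\section{Representation equivalent lattices}\label{lattice_section}

In this section $F$ is a local field of characteristic zero, $\G$ is an isotropic, absolutely simple, adjoint $F$-group, and $G=\G(F)$.

\begin{theorem}\label{main_theorem}
Suppose that $\G$ has one of the types \eqref{types_equation}. For every integer $m\geq 2$ and every compact set $\Omega\subset G$, there are torsion-free cocompact arithmetic lattices $\Gamma_1,\ldots,\Gamma_m\subset G$ with the following properties.
\begin{enumerate}
\item The representations $L^2(\Gamma_j\backslash G)$ are all equivalent.
\item No nontrivial element of any $\Gamma_j$ is conjugate in $G$ to an element of $\Omega$.
\item For $i\neq j$, the lattices $\Gamma_i$ and $\Gamma_j$ are not commensurable. If $F$ is archimedean or $\operatorname{rank}_F\G\geq 2$, they do not even have isomorphic subgroups of finite index.
\end{enumerate}
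\end{theorem}

We first pass from Theorem \ref{trace_theorem} to lattices, and then choose the groups to which it is applied.

\subsection*{From adelic groups to lattices}

Let $H=H_z$ be absolutely simple, and let $v$ be a place of $k$ at which $H$ is not compact. Suppose that $k$ has at least one archimedean place other than $v$, and that $H$ is compact at all such places. These places are then real. For $j=1,\ldots,m$, let $z_j$ be an $S_j$-twist of $z$, let $H_j=H_{z_j}$, and let $\psi_j:H(\A)\to H_j(\A)$ be the associated isomorphism. We use $\psi_j$ to identify $H_j(k_v)$ with $H(k_v)$.

\begin{proposition}\label{lattice_proposition}
Let $\Omega$ be a compact subset of $G=H(k_v)$. There are compact open subgroups $K_j\subset H_j(\A^v)$, where $\A^v$ is the ring of adeles away from $v$, such that the groups
\[
\Gamma_j=H_j(k)\cap(G\times K_j)
\]
are torsion-free cocompact lattices in $G$ satisfying (1) and (2) of Theorem \ref{main_theorem}.
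\end{proposition}

\begin{proof}
Put $H_0=H$ and $\psi_0=\mathrm{id}$, and let $j$ run from $0$ to $m$. We shall take $K_j=\psi_j(K)$, where $K=\prod_{w\neq v}K_w$ is compact and open, and $K_w=H(k_w)$ for archimedean $w$. Since the $H_j$ are anisotropic, any such choice gives cocompact arithmetic lattices.

Suppose that $\gamma\in H_j(k)$ lies in a compact subgroup of $H_j(k_w)$ for every $w\neq v$, and is conjugate into $\Omega$ at $v$. The coefficients of the characteristic polynomial of $\Ad(\gamma)$ then lie in $k$ and in a compact subset of $\A$ depending only on $\Omega$ and $\dim H$. So this polynomial belongs to a finite set $\mathcal P$, independent of $K$.

Fix a finite place $u\neq v$. Choose $K_u$ torsion-free, and so small that the only member of $\mathcal P$ which can be the characteristic polynomial of an element of $\Ad(K_u)$ is $(t-1)^{\dim H}$. Whatever the other factors of $K$ may be, each $\Gamma_j$ is now torsion-free. An element of $\Gamma_j$ that is conjugate into $\Omega$ is both unipotent and semisimple, hence trivial. This gives (2).

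We next choose the other factors so that
\begin{equation}\label{class_equation}
H_j(\A)=H_j(k)\,(G\times K_j)\quad\text{for every }j.
\end{equation}
Start with any $K^0$ having the chosen factor $K_u$. Each set $H_j(k)\backslash H_j(\A)/(G\times\psi_j(K^0))$ is finite. Adjoint groups satisfy weak approximation \cite[Corollaire 5.4]{Sansuc}, so $H_j(k)$ is dense in $H_j(k_u)$. Hence there is a finite set $\Sigma$ of finite places, containing neither $u$ nor $v$, such that each of these double cosets, for each $j$, has a representative in $\prod_{w\in\Sigma}H_j(k_w)$.

Let $K_w=K^0_w$ for $w\notin\Sigma$. For $w\in\Sigma$, let $K_w$ be the stabiliser in $H(k_w)$ of a chamber of its Bruhat--Tits building; this is a compact open subgroup. Let $\eta:\widetilde H_j\to H_j$ be the simply connected cover. The group $\widetilde H_j(k_w)$ is transitive on chambers, so $H_j(k_w)=\eta(\widetilde H_j(k_w))\,\psi_j(K_w)$ for $w\in\Sigma$. Consequently
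\[
H_j(\A)=H_j(k)\ \eta(\widetilde H_j(\A))\ (G\times K_j).
\]
Since $\widetilde H_j(k_v)$ is not compact, the strong approximation theorem \cite[Theorem 7.12]{Platonov-Rapinchuk} says that $\widetilde H_j(k)\widetilde H_j(k_v)$ is dense in $\widetilde H_j(\A)$. So $\eta(\widetilde H_j(\A))\subset H_j(k)(G\times K_j)$, which proves \eqref{class_equation}.

By \eqref{class_equation}, $L^2(\Gamma_j\backslash G)$ is the space of $K_j$-invariants in $L^2(H_j(k)\backslash H_j(\A))$. Apply Theorem \ref{trace_theorem} to the product of $f_v\in C_c^\infty(G)$ and the normalised characteristic function of $K$. Each $K_w$ is stable under inversion, so the second factor is transferred to the normalised characteristic function of $K_j$. We obtain
\[
\Trace\big(f_v\,\big|\,L^2(\Gamma_0\backslash G)\big)=\Trace\big(f'_v\,\big|\,L^2(\Gamma_j\backslash G)\big),
\]
where $f'_v(g)$ is $f_v(g)$ or $f_v(g^{-1})$, according as $v\notin S_j$ or $v\in S_j$. In the second case the integral kernels of $f_v$ and $f'_v$ on $\Gamma_j\backslash G$ are transposes of each other, so they have the same trace. In both cases, then, $L^2(\Gamma_0\backslash G)$ and $L^2(\Gamma_j\backslash G)$ have the same character, and (1) follows.
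\end{proof}

\subsection*{Choosing the inner forms}

The globalisation of $\G$ below is that of Borel and Harder \cite{Borel-Harder}. Nonisomorphic forms obtained by changing the signs of local invariants were used by Prasad and Rapinchuk in \cite[\S 9]{PR_weak}.

\begin{lemma}\label{forms_lemma}
Suppose that $\G$ has one of the types \eqref{types_equation}. For every $m$ there are data $k,v,H,H_1,\ldots,H_m$ as in the preceding subsection, such that:
\begin{enumerate}
\item $k_v\cong F$, and $H\cong\G$ over this field;
\item if $i\neq j$, then ${}^sH_i\not\cong H_j$ for every automorphism $s$ of $k$.
\end{enumerate}
Here ${}^sH_i$ is the $k$-group obtained from $H_i$ by base change along $s$.
\end{lemma}

\begin{proof}
We first choose $k$ and $v$, with $k_v\cong F$, so that archimedean places other than $v$ exist and are all real. For $F=\R$ take $k=\Q(\sqrt2)$, and for $F=\C$ take $k=\Q(\sqrt[3]{2})$. If $F=\Q_p[t]/(P_0)$ with $P_0$ monic, choose a monic $P\in\Q[t]$ of the same degree which is $p$-adically close to $P_0$ and has only real roots. By Krasner's lemma, $k=\Q[t]/(P)$ is as required.

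Weak approximation gives a quadratic extension $L/k$ which is complex at every archimedean place other than $v$, and for which $L\otimes_k k_v$ is the quadratic \'etale algebra attached to the quasi-split inner form of $\G$. Let $H^*$ be the quasi-split adjoint $k$-group of the type of $\G$ attached to $L$. Then $\G$ is an inner form of $H^*$ over $k_v$. At the other archimedean places the compact form is an inner form of $H^*$, since complex conjugation acts on its Dynkin diagram by the opposition involution.

Choose finite places $\q,\p_0,\ldots,\p_m$ of $k$ above distinct rational primes which split completely in $L$ and do not lie under $v$. The group $H^*$ is split at these places, so Theorem \ref{cohomology_theorem}(1) identifies its local cohomology sets there with $\pi_1(H^*)$. This group is cyclic, of order $n+1$, $4$ or $3$ according to the type. Let $c$ be a generator, and note that $c\neq-c$.

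We prescribe a local class at each place:
\begin{itemize}
\item at $v$, a class giving $\G$;
\item at each other archimedean place, a class giving the compact form;
\item at each of $\p_0,\ldots,\p_m$, the class $c$;
\item at each remaining place other than $\q$, the trivial class.
\end{itemize}
The map $\alpha_\q$ is surjective, so the class at $\q$ can be chosen to make the sum of the invariants zero. By Theorem \ref{cohomology_theorem}(2), these classes come from a cocycle $z$. By Examples \ref{twist_examples}(1), $z$ has a $\{\p_j\}$-twist $z_j$ for each $j=1,\ldots,m$. Put $H=H_z$ and $H_j=H_{z_j}$. Then (1) holds.

Suppose that ${}^sH_i\cong H_j$ with $i\neq j$, and let $\ell$ be the prime under $\p_0$. For both $H_i$ and $H_j$, the place $\p_0$ is the only place above $\ell$ at which the group is not quasi-split. So $s$ fixes $\p_0$. It then extends continuously to $k_{\p_0}=\Q_\ell$, and must be the identity. By Examples \ref{twist_examples}(3), $[z_j]$ equals $[z_i]$ or $[\theta(z_i)]$. The first possibility fails at $\p_i$, and the second at $\p_0$: in each case the two local classes are $c$ and $-c$. This proves (2).
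\end{proof}

\begin{proof}[Proof of Theorem \ref{main_theorem}]
Apply Proposition \ref{lattice_proposition} to the groups of Lemma \ref{forms_lemma}. This gives lattices satisfying (1) and (2).

Call a map $G\to G$ \emph{semilinear} if it has the form $\beta\circ s$, where $s:F\to F$ is a homomorphism of fields and $\beta:{}^s\G\to\G$ is an isomorphism of $F$-groups. Every automorphism of $G$ is semilinear, by a theorem of Borel and Tits \cite[Th\'eor\`eme 8.1]{Borel-Tits}. If $F$ is archimedean or $\operatorname{rank}_F\G\geq2$, then every isomorphism between cocompact lattices of $G$ agrees with a semilinear map on a subgroup of finite index. This is the strong rigidity theorem of Mostow \cite{Mostow} and Margulis \cite[Chapter VII]{Margulis}; note that $G\not\cong\PGL_2(\R)$. To prove (3), it is therefore enough to show that no semilinear map $\beta\circ s$ carries a finite-index subgroup $\Lambda_i\subset\Gamma_i$ onto a finite-index subgroup $\Lambda_j\subset\Gamma_j$, for $i\neq j$.

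Suppose that one does. Both subgroups are Zariski dense, by the Borel density theorem. The adjoint traces of a Zariski-dense arithmetic subgroup of an absolutely simple $k$-group generate the field $k$ \cite[Lemma 2.6]{PR_weak}; here arithmetic means with respect to any finite set of places. Since
\[
\Trace\Ad(\beta(s(\gamma)))=s(\Trace\Ad(\gamma))\quad\text{for }\gamma\in\Lambda_i,
\]
we conclude that $s(k)=k$. Now $\beta$ is an isomorphism ${}^sH_i\to H_j$ over $F$, and it sends the Zariski-dense set of $k$-points $s(\Lambda_i)$ to $k$-points. So $\beta$ is defined over $k$, contrary to Lemma \ref{forms_lemma}(2).
\end{proof}

\subsection*{Buildings and symmetric spaces}

The problem of Lubotzky, Samuels and Vishne has the following solution.

\begin{corollary}\label{building_corollary}
Let $F$ be a finite extension of $\Q_p$, let $d\geq 3$, and let $\mathcal B$ be the Bruhat--Tits building of $\PGL_d(F)$. For every $m$ there are torsion-free cocompact arithmetic lattices $\Gamma_1,\ldots,\Gamma_m\subset\PGL_d(F)$ such that the quotients $\Gamma_j\backslash\mathcal B$ are finite simplicial complexes, no two of which have a common finite cover. These complexes have the same joint spectrum of Hecke operators, and the same Laplace spectrum in every dimension, counted with multiplicities.
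\end{corollary}

\begin{proof}
Apply Theorem \ref{main_theorem} to $G=\PGL_d(F)$, taking for $\Omega$ the set of elements that move a given vertex a distance at most $2$. As $G$ is transitive on vertices, each nontrivial element of $\Gamma_j$ moves every vertex a distance at least $3$. So $\Gamma_j\backslash\mathcal B$ is a finite simplicial complex with fundamental group $\Gamma_j$. A common finite cover is excluded by part (3) of the theorem.

The space of cochains of $\Gamma_j\backslash\mathcal B$ in a given dimension is a direct sum, over the $G$-orbits of simplices, of subspaces of $L^2(\Gamma_j\backslash G)$. Each summand consists of the vectors on which the stabiliser of a simplex acts by its orientation character. The Hecke operators, the coboundary maps and their adjoints are given by elements of $C_c^\infty(G)$ that do not depend on $j$. The equivalences in part (1) therefore intertwine them.
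\end{proof}

For archimedean $F$ we obtain the examples asked for by Prasad and Rapinchuk.

\begin{corollary}\label{symmetric_corollary}
Let $F=\R$ or $\C$, let $\G$ have one of the types \eqref{types_equation}, and let $X$ be the symmetric space of $G$. For every $m$ there are $m$ closed arithmetic manifolds covered by $X$ that are isospectral on differential forms of every degree, and no two of which have a common finite cover.
\end{corollary}

\begin{proof}
Take the manifolds $\Gamma_j\backslash X$, and write $X=G/K$. Their square-integrable $r$-forms are the $K$-invariants in $L^2(\Gamma_j\backslash G)\otimes\bigwedge^r(\Lie G/\Lie K)^*$. By Kuga's lemma, the Laplacian acts through the Casimir element on the first factor. Now apply parts (1) and (3) of Theorem \ref{main_theorem}.
\end{proof}

Finally we compare Theorem \ref{main_theorem} with the known necessary conditions. Following \cite{PR_weak}, two lattices are \emph{weakly commensurable} if, for each semisimple element $\gamma$ of infinite order in either one, the other contains such an element $\gamma'$ for which the groups generated by the eigenvalues of $\Ad(\gamma)$ and of $\Ad(\gamma')$ have nontrivial intersection. Representation equivalent cocompact lattices meet the same conjugacy classes of $G$, and so are weakly commensurable \cite{BPR}.

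\begin{corollary}\label{converse_corollary}
Suppose that $\operatorname{rank}_F\G\geq 2$.
\begin{enumerate}
\item The group $G$ contains two representation equivalent, incommensurable cocompact lattices if and only if $\G$ has one of the types \eqref{types_equation}.
\item Let $F$ be nonarchimedean, and let $\G$ have type $D_{2n+1}$ ($n\geq2$) or $E_6$. If two lattices $\Lambda,\Lambda'\subset G$ are weakly commensurable, then there are representation equivalent lattices $\Gamma,\Gamma'$ commensurable with $\Lambda,\Lambda'$ respectively.
\end{enumerate}
\end{corollary}

\begin{proof}
All lattices in $G$ are arithmetic \cite[Chapter IX]{Margulis}. Outside the types \eqref{types_equation}, weakly commensurable arithmetic lattices in $G$ are commensurable; see \cite[Theorem 4]{PR_weak}, and \cite{PR_embedding} and \cite{Garibaldi} for type $D_{2n}$. Together with Theorem \ref{main_theorem}, this proves (1).

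For (2), Theorems 3 and 6 of \cite{PR_weak} say that $\Lambda$ and $\Lambda'$ arise from adjoint groups $H$ and $H'$ over the same number field $k\subset F$, and that these groups have isomorphic Tits indices at every place. Since $\Lambda$ and $\Lambda'$ are lattices in the $p$-adic group $G$, both $H$ and $H'$ are compact at every archimedean place. In types $D_{2n+1}$ and $E_6$, an adjoint group over a local field is determined by its Tits index \cite{Tits}. So $H$ and $H'$ are isomorphic over every completion of $k$. By Examples \ref{twist_examples}(3) we may write $H=H_z$ and $H'=H_{z'}$, where $z'$ is an $S$-twist of $z$. Now apply Proposition \ref{lattice_proposition} with $z_1=z$ and $z_2=z'$.
\end{proof}

\end{document}
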